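\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hau}{{\mathcal H}}
\newcommand{\Per}{{\mathcal P}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\Nb}{{\mathcal N}}
\newcommand{\Gd}{{\mathcal G}}
\newcommand{\pr}{{\mathbf p}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[The sharp quantitative isoperimetric inequality for submanifolds]{The Sharp Quantitative Isoperimetric Inequality\\ for Submanifolds of Codimension at Most Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

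\begin{document}

\begin{abstract}
We prove that the isoperimetric inequality for minimal submanifolds of Euclidean space, and more generally the Michael--Simon--Sobolev inequality, holds with the Euclidean constant in every dimension and in codimension at most four. Brendle's theorem covers codimension at most two. We then establish the sharp quantitative form of the inequality: the isoperimetric deficit of a submanifold controls the square of its distance from a flat round disc. In arbitrary codimension, we prove both the sharp and the quantitative inequality for all submanifolds that are close to a disc in a weak sense.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact $n$-dimensional submanifold of $\R^{n+m}$, $n\geq 2$, with boundary $\de\Sigma$ and mean curvature vector $H$. Let $\omega_n$ be the volume of the unit ball of $\R^n$, and let $r=r(\Sigma)$ be such that $|\Sigma|=\omega_nr^n$. We define the \textit{total boundary} and the \textit{isoperimetric deficit} of $\Sigma$ by
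\[
\Per(\Sigma)=|\de\Sigma|+\int_\Sigma|H|,\qquad
\delta(\Sigma)=\frac{\Per(\Sigma)}{n\omega_nr^{n-1}}-1 .
\]
When $m=0$ the deficit is non-negative by the classical isoperimetric inequality, and it controls the square of the Fraenkel asymmetry by the theorem of Fusco, Maggi and Pratelli \cite{FuMP}. Other proofs of that theorem are due to Figalli, Maggi and Pratelli \cite{FiMP}, to Cicalese and Leonardi \cite{CL}, and to Hensel and Laux \cite{HL}. The proof in \cite{CL} has two parts. A Selection Principle reduces the problem to nearly spherical sets, and Fuglede's estimate \cite{Fug} settles it for those sets.

When $m\geq1$, even the sign of $\delta(\Sigma)$ is a long-standing problem. It is conjectured that every minimal submanifold satisfies
\begin{equation}\label{iso}
|\de\Sigma|\geq n\omega_n^{1/n}|\Sigma|^{(n-1)/n}.
\end{equation}
Carleman \cite{Car} proved this for two-dimensional discs. Surfaces with other restrictions on the topology or on the boundary were treated in \cite{Reid,OS,LSY,Choe}. Almgren \cite{Alm} proved \eqref{iso} for area minimizers in all dimensions and codimensions. Allard \cite{All} and Michael and Simon \cite{MS} obtained a non-sharp inequality for arbitrary submanifolds. Finally, Brendle \cite{Br} proved that $\delta(\Sigma)\geq0$ for every $\Sigma$ when $m\leq2$ (see also \cite{BE}). To our knowledge, this is the largest range of codimensions in which the conjecture has been established, even for $n=2$. Our first result doubles it.

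\begin{teo}[The sharp inequality]\label{teo:sharp}
Let $m\leq4$. For every $\Sigma\subset\R^{n+m}$ and every smooth function $f>0$ on $\Sigma$,
\begin{equation}\label{sob}
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\de\Sigma}f\ \geq\ n\omega_n^{1/n}\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n}.
\end{equation}
In particular $\delta(\Sigma)\geq0$, and \eqref{iso} holds for all minimal submanifolds of codimension at most four.
\end{teo}

Our second result is the quantitative form of this inequality. For an affine $n$-plane $\Pi$, let $\pr_\Pi$ be the orthogonal projection onto $\Pi$. We define the \textit{asymmetry} $\alpha(\Sigma)$ by
\[
\alpha(\Sigma)^2=\inf_D\bigg\{\Big(\frac{2|D\setminus\pr_\Pi(\Sigma)|}{|D|}\Big)^2
+\frac1{|D|}\int_\Sigma\Big(|T_x\Sigma-\Pi|^2+\min\Big\{1,\frac{\dist(x,\Pi)^2}{r^2}\Big\}\Big)\bigg\}.
\]
Here $D$ ranges over the flat round $n$-discs of radius $r$ in $\R^{n+m}$, $\Pi$ is the plane of $D$, and $|T_x\Sigma-\Pi|$ is the Hilbert--Schmidt distance between the projections onto the corresponding linear subspaces. The three terms measure the shape of the projection of $\Sigma$, its tilt and its height. The asymmetry is bounded and invariant under similarities, and it vanishes only on flat round discs. For $m=0$ it is the Fraenkel asymmetry.

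\begin{teo}[The sharp quantitative inequality]\label{teo:quant}
Let $m\leq4$. There is $c=c(n)>0$ such that every $\Sigma\subset\R^{n+m}$ satisfies
\begin{equation}\label{QII}
\delta(\Sigma)\geq c\Big(\alpha(\Sigma)^2+r^{1-n}\int_\Sigma|H|\Big).
\end{equation}
\end{teo}

Ellipsoids show that the exponent $2$ is optimal. The case $m=0$ is the theorem of \cite{FuMP}, which we do not use. For $m\geq1$ the closest earlier result is by B\"ogelein, Duzaar and Fusco \cite{BDF}. They proved a sharp quantitative form of Almgren's inequality, in every codimension, which concerns area-minimizing fillings. Theorem \ref{teo:quant} assumes no minimality of any kind, and it appears to be new already for minimal surfaces in $\R^3$.

Our third result holds in every codimension. We say that $\Sigma$ is \textit{$\eps$-nearly flat} if there are an $n$-plane $\Pi$ and a ball $B\subset\R^{n+m}$ of radius $r$ such that
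\[
|\pr_\Pi(\Sigma\cap B)|\geq(1-\eps)|\Sigma|.
\]
Such a submanifold need not be a graph, and its topology and diameter are arbitrary.

\begin{teo}[Nearly flat submanifolds]\label{teo:local}
For all $n\geq2$ and $m\geq0$ there are $\eps,c>0$ such that \eqref{QII} holds for every $\eps$-nearly flat $\Sigma\subset\R^{n+m}$.
\end{teo}

For $m\geq5$ we do not prove \eqref{iso} beyond this class. The constants in Theorems \ref{teo:quant} and \ref{teo:local} come from compactness arguments and are not explicit.

We now describe the proofs. Theorem \ref{teo:sharp} starts from Brendle's version of the Alexandrov--Bakelman--Pucci method (see \cite{Cab} for the flat case), in which a subset of the normal bundle of $\Sigma$ is mapped onto the unit ball of $\R^{n+m}$. We use the set of \textit{global} contact points. This turns the usual volume inequality into an identity, valid for balls of every radius, and it makes the fibers of the contact set convex. The main new observation is that, for a convex set $K\subset\R^4$, the volume of $B_{\sqrt s}\setminus K$ is a convex function of $s$. We can therefore differentiate the identity \textit{twice} with respect to the squared radius. Each derivative pays for two codimensions.

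Theorem \ref{teo:quant} follows the two-part scheme of \cite{CL}. However, our submanifolds do not minimize area, and the regularity theory behind the Selection Principle is not available. In Section \ref{sect:red} we use the remainder term in the proof of Theorem \ref{teo:sharp} to show that a small deficit forces $\Sigma$ to be nearly flat. In Section \ref{sect:fug} we prove a Fuglede-type estimate under this weak hypothesis alone, which gives Theorem \ref{teo:local}. There we bound $|\Sigma|$ by the area of a cone over $\de\Sigma$, an idea that is classical for surfaces (see \cite{Cha,Choe}), and we use the degree modulo two in place of a graph representation. In codimension zero, a Fuglede estimate without a graph assumption was obtained in \cite{HL} by calibrations.

\section{Notation and preliminaries}

We write $B_t$ for the open ball of radius $t$ centered at the origin, and $|A|$ for the Hausdorff measure of a set $A$ in its natural dimension. A \textit{submanifold} is always compact, smooth, embedded and $n$-dimensional. It may be disconnected or non-orientable, and its boundary $\Gamma=\de\Sigma$ may be empty. We denote by $\nu$ the outer unit conormal, by $\II$ the second fundamental form, by $H$ its trace, and by $\pr_x$ the projection onto $T_x\Sigma$. The measure
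\[
\mu=\Hau^{n-1}\lfloor\Gamma+|H|\,\Hau^n\lfloor\Sigma
\]
has total mass $\Per(\Sigma)$. For every smooth vector field $X$ on $\R^{n+m}$,
\begin{equation}\label{firstvar}
\int_\Sigma\mdiv_\Sigma X=\int_\Gamma X\cdot\nu-\int_\Sigma X\cdot H .
\end{equation}
The inequality of \cite{All,MS} states that there is $c_0=c_0(n)>0$ such that, in every codimension,
\begin{equation}\label{MS}
\Per(\Sigma)\geq c_0|\Sigma|^{(n-1)/n}.
\end{equation}
By approximation, \eqref{MS} also holds when $\Sigma$ has corners.

We recall the degree modulo two. Let $Y$ be $\R^k$ or the sphere $S^k$. Let $M$ be a compact $k$-manifold, possibly with boundary and corners, and let $g:M\to Y$ be smooth. The degree modulo two of $g$ is locally constant on $Y\setminus g(\de M)$. At almost every point it equals the parity of the number of preimages. It does not change along a homotopy at points that avoid the images of $\de M$. We call the open set $O$ where it equals one the \textit{odd set} of $g$. Since $\de O\subset g(\de M)$, the set $O$ has finite perimeter and (see \cite[Chapter 3]{AFP})
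\begin{equation}\label{odd}
|D\chi_O|\leq\Hau^{k-1}\lfloor g(\de M).
\end{equation}

Finally, let $w:\R^N\to(-\infty,+\infty]$ be convex, lower semicontinuous and not identically $+\infty$, and let $T>0$. By \cite{Mor}, the resolvent $R=(\mathrm{Id}+T\de w)^{-1}$ is defined on all of $\R^N$, is $1$-Lipschitz, and is the gradient of a convex function.

\section{The sharp inequality}\label{sect:sharp}

We begin with the property of convex sets on which Theorem \ref{teo:sharp} rests. For a closed convex set $K\subset\R^4$, possibly empty, put
\[
\ell_K(\sigma)=\frac{\Hau^3(\de B_{\sqrt\sigma}\setminus K)}{2\sqrt\sigma}\quad\text{if }\sigma>0,\qquad
\ell_K(\sigma)=0\quad\text{if }\sigma\leq0 .
\]
Thus $|\{y\in\R^4:|y|^2<\sigma\}\setminus K|=\int_{-\infty}^\sigma\ell_K$.

\begin{lemma}[Monotonicity]\label{lemma:convex}
The function $e^{-\sigma/4}\ell_K(\sigma)$ is non-decreasing on $(-\infty,1]$.
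\end{lemma}

\begin{proof}
Since $\sigma^{1/4}e^{-\sigma/4}$ increases on $(0,1]$, it suffices to show that $\sigma^{-1/4}\ell_K(\sigma)$ is non-decreasing for $\sigma>0$. If $K$ is empty, then $\ell_K(\sigma)=\pi^2\sigma$. Otherwise, let $y_0$ be the point of $K$ closest to the origin. For $0<\sigma\leq|y_0|^2$ we still have $\ell_K(\sigma)=\pi^2\sigma$. If $y_0\neq0$, then $K\subset\{y\cdot y_0\geq|y_0|^2\}$, so $\ell_K$ is continuous at $|y_0|^2$. It remains to consider $\sigma>|y_0|^2$.

We use polar coordinates centered at $y_0$. For $\omega\in S^3$ set
\[
q=\sqrt{\sigma-|y_0|^2+(y_0\cdot\omega)^2},\qquad t=q-y_0\cdot\omega .
\]
Then $0<t\leq2q$ and $q^2\leq\sigma$. The ray from $y_0$ in direction $\omega$ meets $\de B_{\sqrt\sigma}$ at $y_0+t\omega$, and the cosine of its angle with the normal is $q/\sqrt\sigma$. Hence
\[
\ell_K(\sigma)=\frac12\int_{S^3}\chi_{\{y_0+t\omega\notin K\}}\,\frac{t^3}{q}\,d\omega .
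\]
We have $\de_\sigma t=\de_\sigma q=1/(2q)$. As $K$ is convex and contains $y_0$, the characteristic function is non-decreasing in $\sigma$. Moreover,
\[
\de_\sigma\log\frac{t^3}{q}=\frac1{2q}\Big(\frac3t-\frac1q\Big)\geq\frac1{4q^2}\geq\frac1{4\sigma},
\]
and the lemma follows.
\end{proof}

We next recall the construction of \cite{Br}. Let $\Sigma\subset\R^{n+4}$ be connected, let $f>0$ be smooth, and put $\Lambda=f^{n/(n-1)}$. Assume the normalization
\begin{equation}\label{norm}
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_\Gamma f=n\int_\Sigma\Lambda .
\end{equation}
Then the Neumann problem
\[
\mdiv(f\nabla u)=n\Lambda-\sqrt{|\nabla f|^2+f^2|H|^2}\quad\text{in }\Sigma,\qquad \nabla u\cdot\nu=1\quad\text{on }\Gamma
\]
has a solution. The right-hand side is Lipschitz, so $u\in C^2(\Sigma)$. For $x\in\Sigma\setminus\Gamma$ and $y\in T_x^\perp\Sigma$ we set
\[
\Phi(x,y)=\nabla u(x)+y,\qquad M(x,y)=\nabla^2u(x)-\langle\II(x),y\rangle .
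\]
Let $\Nb$ be the set of these pairs with $|\Phi|^2=|\nabla u|^2+|y|^2<1$, endowed with the measure $dy\,dx$. With respect to the splitting into tangent and normal directions, $D\Phi$ is block triangular with diagonal blocks $M$ and $\mathrm{Id}$. Thus the Jacobian of $\Phi$ is $|\det M|$. By the Cauchy--Schwarz inequality, whenever $|\Phi|\leq1$ we have
\begin{equation}\label{trace}
\tr M=n\Lambda^{1/n}-\frac{\sqrt{|\nabla f|^2+f^2|H|^2}+\nabla f\cdot\nabla u+fH\cdot y}{f}\leq n\Lambda^{1/n}.
\end{equation}

We define the \textit{global contact fiber} at $x$ as
\[
K_x=\big\{y\in T_x^\perp\Sigma:\ |\Phi(x,y)|\leq1,\ \ u(z)\geq u(x)+\Phi(x,y)\cdot(z-x)\ \text{ for all }z\in\Sigma\big\}.
\]
It is a compact convex set. We put $J(x,y)=\det M(x,y)$ if $y\in K_x$, and $J(x,y)=0$ otherwise. For $y\in K_x$, the second order condition at a minimum gives $M(x,y)\geq0$. Hence $0\leq J\leq\Lambda$, by \eqref{trace} and the arithmetic-geometric mean inequality.

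\begin{prop}[The inequality with a remainder]\label{prop:rem}
Under the normalization \eqref{norm},
\begin{equation}\label{rem}
\int_\Sigma\Lambda-\omega_n\ \geq\ \frac1{4\pi^2}\int_{\Nb}(\Lambda-J)\ \geq\ 0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\xi\in\R^{n+4}$ with $|\xi|<1$. The function $z\mapsto u(z)-\xi\cdot z$ has positive conormal derivative on $\Gamma$. So each of its minimum points $x$ is interior, and $\xi=\Phi(x,y)$ for some $y\in K_x$. Every such $x$ is a subgradient at $\xi$ of the convex function $\xi\mapsto\max_{z\in\Sigma}(\xi\cdot z-u(z))$. Therefore $x$ is unique for almost every $\xi$. The area formula now gives the identity
\[
\int_{\{|\Phi|^2<s\}}J=\omega_{n+4}\,s^{\frac n2+2},\qquad 0\leq s\leq1 .
\]
Since $\omega_4=\pi^2/2$, we obtain
\[
G(s):=\int_{\{|\Phi|^2<s\}}(\Lambda-J)=\frac{\pi^2}2\int_\Sigma\Lambda\,(s-|\nabla u|^2)_+^2-\omega_{n+4}\,s^{\frac n2+2}.
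\]
In particular $G\in C^{1,1}([0,1])$. As $(n+2)(n+4)\omega_{n+4}=4\pi^2\omega_n$, for almost every $s$ we have
\begin{equation}\label{G2}
G''(s)=\pi^2\Big(\int_{\{|\nabla u|^2<s\}}\Lambda-\omega_ns^{n/2}\Big)\leq\pi^2\Big(\int_\Sigma\Lambda-\omega_ns^{n/2}\Big).
\end{equation}

We now bound $G''$ from below. The matrix $M(x,y)$ is affine in $y$, and $\det^{1/n}$ is concave on non-negative symmetric matrices. Hence, for $t>0$, the set $K_{x,t}=\{y:J(x,y)\geq t\}$ is a compact convex subset of $T_x^\perp\Sigma\cong\R^4$. Writing $\Lambda-J=\int_0^\Lambda\chi_{\{J<t\}}\,dt$, we find that $G(s)=\int_0^sL$, where
\[
L(s)=\int_\Sigma\int_0^{\Lambda(x)}\ell_{K_{x,t}}\big(s-|\nabla u(x)|^2\big)\,dt\,dx .
\]
By Lemma \ref{lemma:convex}, $e^{-s/4}L(s)$ is non-negative and non-decreasing on $[0,1]$. The same is then true of $e^{-s/4}G'(s)$, so that $G''\geq G'/4\geq0$ almost everywhere. We insert this in \eqref{G2} and let $s\to1$ to get
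\[
\pi^2\Big(\int_\Sigma\Lambda-\omega_n\Big)\geq\frac{G'(1)}4\geq\frac{G(1)}4 .
\]
The last step uses the convexity of $G$ and $G(0)=0$. This is \eqref{rem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:sharp}]
We regard $\Sigma$ as a submanifold of $\R^{n+4}$. Since $t\mapsto t^{(n-1)/n}$ is subadditive, we may assume that $\Sigma$ is connected. The left-hand side of \eqref{sob} is positive by \eqref{MS}, so we can multiply $f$ by a constant to achieve \eqref{norm}. Then \eqref{sob} is equivalent to $\int_\Sigma\Lambda\geq\omega_n$, which follows from \eqref{rem}.
\end{proof}

\begin{oss}\rm
In codimension $2k$ the same computation requires $k$ derivatives of $G$. For $k=1$ the inequality $J\leq\Lambda$ is enough, and one recovers the result of \cite{Br}. For $k=2$ we used the convexity of the fibers. When $K$ is a ball centered at the origin, $\ell_K$ has a jump. Convexity of the fibers therefore gives no sign for a third derivative.
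\end{oss}

\section{The reduction to nearly flat submanifolds}\label{sect:red}

The next theorem plays the role that the Selection Principle has in \cite{CL}.

\begin{teo}[Reduction]\label{teo:red}
Let $m\leq4$ and $\eps>0$. There is $\delta_0=\delta_0(n,\eps)>0$ such that every $\Sigma\subset\R^{n+m}$ with $\delta(\Sigma)<\delta_0$ is $\eps$-nearly flat.
\end{teo}

\begin{proof}
By Theorem \ref{teo:sharp}, it suffices to take $\Sigma_j\subset\R^{n+m}\subset\R^{n+4}$ with $\delta(\Sigma_j)\to0$ and to show that infinitely many $\Sigma_j$ are $\eps$-nearly flat.

Let $v_i$ be the fractions of $|\Sigma_j|$ carried by the connected components of $\Sigma_j$. Theorem \ref{teo:sharp} gives
\[
1+\delta(\Sigma_j)\geq\sum_iv_i^{(n-1)/n}\geq(\max_iv_i)^{-1/n}.
\]
So the largest component carries a fraction tending to $1$, and its deficit tends to $0$. As $\eps$ is arbitrary, we may assume that $\Sigma_j$ is connected.

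We rescale so that $\Per(\Sigma_j)=n|\Sigma_j|$. Then $|\Sigma_j|=\omega_n(1+\delta(\Sigma_j))^n$, and the construction of Section \ref{sect:sharp} applies with $f=1$. After a translation, and after adding a constant to $u_j$, we may assume that $0\in\Sigma_j$ and $u_j\geq u_j(0)=0$.

By \eqref{rem} there are $\eps_j\to0$ such that the sets $\Gd_j=\{(x,y)\in\Nb_j:J_j\geq1-\eps_j\}$ satisfy $|\Nb_j\setminus\Gd_j|\to0$. On $\Gd_j$ we have $M_j\geq0$, $\tr M_j\leq n$ and $\det M_j\geq1-\eps_j$. Hence
\begin{equation}\label{MtoI}
\sup_{\Gd_j}|M_j-\mathrm{Id}|\to0 .
\end{equation}
We fix $T>2$ with $\big(\frac{T-2}{T+1}\big)^n>1-\eps$, and set $\Psi_j(x,y)=x+T\Phi_j(x,y)$.

\medskip\noindent
\textit{Step 1. The set $Z_j=B_T\setminus\Psi_j(\Gd_j)$ has measure tending to zero.} We slide paraboloids, as in \cite{Sav}. Given $z\in B_T$, let $x$ minimize $u_j(x)+|x-z|^2/(2T)$ on $\Sigma_j$. Comparison with the origin gives $|x-z|\leq|z|<T$. The Neumann condition then shows that $x$ is an interior point. The first and second order conditions say that $z=\Psi_j(x,y)$ for some $(x,y)\in\Nb_j$ with $\mathrm{Id}+TM_j\geq0$. At such points the Jacobian of $\Psi_j$ is
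\[
T^4\det(\mathrm{Id}+TM_j)\leq T^4(1+T)^n,
\]
by \eqref{trace}. Therefore $|Z_j|\leq T^4(1+T)^n|\Nb_j\setminus\Gd_j|\to0$.

\medskip\noindent
\textit{Step 2. The resolvents converge to a multiple of a projection.} Let $w_j$ be the largest convex function on $\R^{n+4}$ that does not exceed $u_j$ on $\Sigma_j$. It equals $+\infty$ outside the convex hull of $\Sigma_j$. Let $R_j=(\mathrm{Id}+T\de w_j)^{-1}$. Then $R_j(0)=0$, and $R_j$ takes values in $\R^{n+m}$. If $(x,y)\in\Gd_j$, then $y\in K_x$, so $\Phi_j(x,y)\in\de w_j(x)$. This means that
\begin{equation}\label{inverse}
R_j(\Psi_j(x,y))=x\qquad\text{on }\Gd_j .
\end{equation}

Almost every $z\in\Psi_j(\Gd_j)$ is a point of differentiability of $R_j$ and the image of a density point $(x,y)$ of $\Gd_j$. We may differentiate \eqref{inverse} there. Variations of $y$ show that $DR_j(z)$ vanishes on $T_x^\perp\Sigma_j$. Variations of $x$ then give
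\[
DR_j(z)=(\mathrm{Id}+TM_j)^{-1}\pr_x .
\]
Write $(1+T)R_j=\nabla\psi_j$ with $\psi_j(0)=0$. The Hessians $\nabla^2\psi_j$ are uniformly bounded. By \eqref{MtoI} and Step 1, their distance from the set of orthogonal projections of rank $n$ tends to zero in $L^2(B_T)$. In particular $\Delta\psi_j\to n$ in $L^2(B_T)$.

We conclude as in the classical proof of Liouville's rigidity theorem (see \cite{FJM}). Along a subsequence, $\psi_j\to\psi$ in $C^1(\overline B_T)$, and $\Delta\psi=n$. By interior elliptic estimates the convergence also holds in $W^{2,2}_{\rm loc}(B_T)$. Hence $\nabla^2\psi$ is everywhere an orthogonal projection of rank $n$. Its entries are harmonic and $|\nabla^2\psi|^2=n$, so
\[
0=\Delta|\nabla^2\psi|^2=2|\nabla^3\psi|^2 .
\]
Thus $R_j\to\pr_\Pi/(1+T)$ uniformly on $B_T$, for a linear $n$-plane $\Pi\subset\R^{n+m}$.

\medskip\noindent
\textit{Step 3. Conclusion.} By Fubini's theorem there are $z_j\in\Pi^\perp\cap B_1$ with $\Hau^n(Z_j\cap(z_j+\Pi))\to0$. The maps
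\[
\zeta\mapsto\pr_\Pi R_j(z_j+\zeta),\qquad\zeta\in\Pi\cap\overline B_{T-1},
\]
are $1$-Lipschitz and converge uniformly to $\zeta/(1+T)$. By degree theory, for large $j$ their images contain $\Pi\cap B_{(T-2)/(T+1)}$. The image of the set $\{\zeta:z_j+\zeta\in Z_j\}$ has measure tending to zero. For all other $\zeta$ we have $R_j(z_j+\zeta)\in\Sigma_j\cap B_1$, by \eqref{inverse}. Therefore
\[
\liminf_j|\pr_\Pi(\Sigma_j\cap B_1)|\geq\omega_n\Big(\frac{T-2}{T+1}\Big)^n>(1-\eps)\omega_n .
\]
Since $r(\Sigma_j)\geq1$ and $r(\Sigma_j)\to1$, the proof is complete.
\end{proof}

\section{A Fuglede estimate for nearly flat submanifolds}\label{sect:fug}

In this section $m\geq0$ is arbitrary, and we prove Theorem \ref{teo:local}. Let $\Pi=\R^n\times\{0\}$ and $\pr=\pr_\Pi$. Let $D$ be the unit disc of $\Pi$, and let $S=\de D$. We write $x=x'+h$ with $x'\in\Pi$ and $h\in\Pi^\perp$. For $x'\neq0$ we set
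\[
\theta=\frac{x'}{|x'|},\qquad a=|x'|-1,\qquad F=(a,h),
\]
so that $|F(x)|=\dist(x,S)$.

We consider sequences $\Sigma=\Sigma_j$ and usually omit the index. The symbol $o(1)$ refers to $j\to\infty$. We denote by $E\subset\Pi$ the odd set of $\pr|_\Sigma$. The main step is the following estimate.

\begin{prop}\label{prop:fug}
There is $c=c(n,m)>0$ with the following property. If
\begin{equation}\label{hyp}
|\Sigma|=\omega_n,\qquad\Per(\Sigma)\leq n\omega_n+o(1),\qquad\Sigma\subset B_{1+o(1)},\qquad|E\triangle D|=o(1),
\end{equation}
then \eqref{QII} holds for all large $j$.
\end{prop}

The proof needs four lemmas, in which \eqref{hyp} is always assumed. The first one fixes the position of $\Sigma$.

\begin{lemma}[Normalization]\label{lemma:norm}
There are $\eps_j\to0$ such that $\theta(\Gamma\cap\{|F|\leq\eps_j\})$ covers $S$ up to a set of measure $o(1)$, and $\mu$ converges weakly to $\Hau^{n-1}\lfloor S$. Moreover, after rigid motions that preserve \eqref{hyp}, we may assume that
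\begin{equation}\label{moments}
\int_\Gamma x=0,\qquad\int_\Gamma x'\otimes h=0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $s_j\to0$ with $\Sigma\subset B_{1+s_j}$ and $|E\triangle D|\leq s_j^2$. For all $\theta\in S$ outside a set of measure $O(s_j)$, the segment $\{t\theta:1-s_j<t<1\}$ meets $E$. The ray through $\theta$ leaves $E$ by the radius $1+s_j$, and $\de E\subset\pr(\Gamma)$. So $\Gamma$ contains a point with direction $\theta$ and $|a|\leq s_j$. At this point $|h|^2\leq(1+s_j)^2-(1-s_j)^2=4s_j$. This proves the covering property with $\eps_j=3\sqrt{s_j}$.

On $\{|F|\leq\eps_j\}$ the map $\theta$ expands areas by a factor at most $1+o(1)$, while the total mass of $\mu$ is at most $|S|+o(1)$. The weak convergence follows.

Consequently the barycenter of $\Gamma$ tends to $0$, and its matrix of second moments about the barycenter tends to $\omega_n\pr$. We move the barycenter to the origin, and we rotate the span of the top $n$ eigenvectors onto $\Pi$. This gives \eqref{moments}. These rigid motions can be joined to the identity by paths of length $o(1)$. Along such a path the projection of $\Gamma$ sweeps a set of measure $o(1)$, and the odd set changes only there. Hence \eqref{hyp} is preserved.
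\end{proof}

We now isolate a graphical part of $\Gamma$. Let $\kappa>0$ be a small number, which will be chosen depending only on $n$ and $m$. The constants $c,C$ depend only on $n$ and $m$. The constants $c_\kappa,C_\kappa$ and the symbols $O(\cdot)$, $o(\cdot)$ may also depend on $\kappa$.

By Sard's theorem and the coarea formula, there is $\eta\in(\kappa^3/2,\kappa^3)$ such that $\{|F|=\eta\}$ is transversal to $\Gamma$ and the manifold $W=\Gamma\cap\{|F|\leq\eta\}$ satisfies
\begin{equation}\label{shell}
\Hau^{n-2}(\de W)\leq4\kappa^{-3}\,\big|\Gamma\cap\{\kappa^3/2<|F|<\kappa^3\}\big| .
\end{equation}
In the next three lemmas, $\nabla$ applied to components of $F$ is the gradient along $\Gamma$. We put $\tau^2=|\nabla a|^2+|\nabla h|^2$. A tangent vector $v$ satisfies $|v|^2=(1+a)^2|d\theta(v)|^2+|dF(v)|^2$. Hence the Jacobian of $\theta:W\to S$ is
\begin{equation}\label{jac}
J_\theta=(1+a)^{1-n}\sqrt{\det(\mathrm{Id}-dF^{t}dF)}\leq(1+a)^{1-n}e^{-\tau^2/2}.
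\end{equation}
For $\vartheta\in S$, let $k(\vartheta)$ be the number of points of $W$ with direction $\vartheta$. We define
\[
\Gamma_0=\{x\in W:\ \tau(x)<\kappa,\ k(\theta(x))=1\},\qquad b=\mu(\R^{n+m}\setminus\Gamma_0),
\]
and
\[
\En=b+\int_{\Gamma_0}\big(|F|^2+\tau^2\big).
\]
Note that $\int_\Sigma|H|\leq b$. The map $\theta$ is injective on $\Gamma_0$, and $|J_\theta-1|\leq C\kappa$ there.

\begin{lemma}[Smallness]\label{lemma:small}
We have $\En=o(1)$, and
\[
\Hau^{n-2}(\de W)\leq C_\kappa\En,\qquad|\{k=0\}|=o(\En),\qquad|S\setminus\theta(\Gamma_0)|\leq C\En .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:norm}, $\int_W|F|=o(1)$, and $k\geq1$ outside a set of measure $o(1)$. By \eqref{jac},
\[
n\omega_n-o(1)\leq\int_Sk=\int_WJ_\theta\leq\int_We^{-\tau^2/2}+o(1)\leq\Per(\Sigma)+o(1)\leq n\omega_n+o(1).
\]
It follows that $\mu(\R^{n+m}\setminus W)$, $\int_W\tau^2$ and $\int_S|k-1|$ all tend to zero. A point of $W\setminus\Gamma_0$ either has $\tau\geq\kappa$, or has $J_\theta\geq1/2$ and lies over $\{k\geq2\}$. Thus $b=o(1)$ and $\En=o(1)$.

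The set on the right-hand side of \eqref{shell} has measure at most $b+4\kappa^{-6}\int_{\Gamma_0}|F|^2$. This gives the bound for $\de W$.

The set $A\subset S$ where $k$ is even has measure $o(1)$. By \eqref{odd}, its perimeter is at most $C\Hau^{n-2}(\de W)$. The isoperimetric inequality on $S$ gives
\[
|\{k=0\}|\leq|A|\leq C|A|^{1/(n-1)}\Hau^{n-2}(\de W)=o(\En).
\]
Finally, $|S\setminus\theta(\Gamma_0)|\leq|\{k=0\}|+Cb$.
\end{proof}

For $x\in\Gamma_0$, let $x^\top$ and $x^\perp$ be the components of $x$ tangent and normal to $\Gamma$, and let $e=x^\perp/|x^\perp|$.

\begin{lemma}[Expansion]\label{lemma:exp}
If $\kappa$ is small and $j$ is large, then
\begin{equation}\label{exp}
\begin{split}
\Per(\Sigma)-n\omega_n\geq{}&\int_{\Gamma_0}\Big(\frac{|\nabla a|^2-(n-1)a^2}{2}+\frac{|\nabla h|^2-(n-1)|h|^2}{2n}\Big)\\
&-C\kappa\int_{\Gamma_0}\big(|F|^2+\tau^2\big)+c\int_{\Gamma_0}|\nu-e|^2+c\kappa^2b-o(\En).
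\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We bound $n\omega_n$ from above in two ways. First, \eqref{firstvar} with $X(x)=x$ gives
\[
n\omega_n\leq\int_\Gamma x\cdot\nu+\int_\Sigma|x||H| .
\]
Second, let $W_*$ be the part of $W$ over $\{k\geq2\}$. Since $k-1\geq k/2$ on that set, the area formula and Lemma \ref{lemma:small} give
\[
n\omega_n=|S|\leq\int_WJ_\theta-\frac12\int_{W_*}J_\theta+o(\En).
\]
We combine these bounds with weights $(n-1)/n$ and $1/n$, and obtain
\[
\Per(\Sigma)-n\omega_n\geq\int_\Gamma\Big(1-\frac{n-1}n\,x\cdot\nu-\frac{J_\theta}{n}\big(\chi_W-\tfrac12\chi_{W_*}\big)\Big)+\int_\Sigma\Big(1-\frac{n-1}n|x|\Big)|H|-o(\En).
\]
Recall that $|x|\leq1+o(1)$ and $\eta\leq\kappa^3$. The coefficient of $|H|$ is at least $1/(2n)$, and so is the first integrand on $\Gamma\setminus W$. By \eqref{jac}, the first integrand is at least $1/(4n)$ on $W_*$. On $W\cap\{\tau\geq\kappa\}$ it is at least
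\[
\frac1n\big(1-(1+C\kappa^3)e^{-\kappa^2/2}\big)-o(1)\geq c\kappa^2 .
\]
These contributions add up to at least $c\kappa^2b$.

On $\Gamma_0$ we have
\[
x^\top=\tfrac12\nabla|x|^2=(1+a)\nabla a+\sum_ih_i\nabla h_i,\qquad|x^\perp|^2=(1+a)^2+|h|^2-|x^\top|^2 .
\]
Since $\nu$ is normal to $\Gamma$, we also have $x\cdot\nu=|x^\perp|\,(1-\frac12|\nu-e|^2)$. Together with \eqref{jac}, this yields
\begin{align*}
x\cdot\nu&\leq1+a+\tfrac12|h|^2-\tfrac12|\nabla a|^2-\tfrac14|\nu-e|^2+C\kappa(|F|^2+\tau^2),\\
J_\theta&\leq1-(n-1)a+\tfrac12n(n-1)a^2-\tfrac12\tau^2+C\kappa(|F|^2+\tau^2).
\end{align*}
In the expression $1-\frac{n-1}nx\cdot\nu-\frac1nJ_\theta$ the constant and linear terms cancel. The remaining terms are those in \eqref{exp}.
\end{proof}

Both quadratic forms in \eqref{exp} are multiples of Fuglede's form \cite{Fug}, which is coercive on spherical harmonics of degree at least two. The next lemma makes this fact available on the irregular set $\Gamma_0$.

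\begin{lemma}[Spectral gap]\label{lemma:gap}
Along the indices $j$ for which $\Per(\Sigma)-n\omega_n\leq\En$, each scalar component $\phi$ of $F$ satisfies
\[
\int_{\Gamma_0}\phi^2\leq\frac{1+C\kappa}{2n}\int_{\Gamma_0}|\nabla\phi|^2+o(\En).
\]
\end{lemma}

\begin{proof}
We first build a function on the whole sphere. For almost every $t\in(-\eta,\eta)$, the set $W_t=W\cap\{\phi/t\geq1\}$ is a compact manifold with corners, and
\[
\de W_t\subset(W\cap\{\phi=t\})\cup\de W .
\]
Let $O_t\subset S$ be the odd set of $\theta|_{W_t}$, and define
\[
f_\phi=\int_{-\eta}^\eta\sgn(t)\,\chi_{O_t}\,dt .
\]
Then $|f_\phi|\leq2\eta$, and $f_\phi(\theta(x))=\phi(x)$ for almost every $x\in\Gamma_0$. By Lemma \ref{lemma:small}, $f_\phi\to0$ in $L^n(S)$.

\medskip\noindent
\textit{High modes.} Let $g$ be the projection of $f_\phi$ onto the spherical harmonics of degree at least two, and let $\psi$ solve $-\Delta\psi=g$ on $S$. The eigenvalue in degree two is $2n$, and $W^{2,n}(S)$ embeds in $C^1(S)$. Therefore
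\[
\|\nabla\psi\|_{L^2}^2\leq\frac{\|g\|_{L^2}^2}{2n},\qquad\|\nabla\psi\|_{L^\infty}\leq C\|f_\phi\|_{L^n}=o(1).
\]
We integrate by parts on each $O_t$, and then use \eqref{odd}, the coarea formula and Lemma \ref{lemma:small}:
\begin{align*}
\|g\|_{L^2}^2=-\int_Sf_\phi\,\Delta\psi
&\leq(1+C\kappa)\int_{-\eta}^\eta\int_{\de W_t}|\nabla\psi|\circ\theta\ d\Hau^{n-2}\,dt\\
&\leq(1+C\kappa)\int_{\Gamma_0}(|\nabla\psi|\circ\theta)\,|\nabla\phi|+C\|\nabla\psi\|_{L^\infty}\big(b+\Hau^{n-2}(\de W)\big)\\
&\leq\frac{1+C\kappa}{\sqrt{2n}}\,\|g\|_{L^2}\,\|\nabla\phi\|_{L^2(\Gamma_0)}+o(\En).
\end{align*}
By Young's inequality, $\|g\|_{L^2}^2\leq\frac{1+C\kappa}{2n}\int_{\Gamma_0}|\nabla\phi|^2+o(\En)$.

\medskip\noindent
\textit{Low modes.} By \eqref{jac}, on $\Gamma_0$ we have
\[
1=(1+(n-1)a)J_\theta+O(a^2+\tau^2).
\]
Replacing $\Gamma$ by $\Gamma_0$, or $\theta(\Gamma_0)$ by $S$, changes the integral of a bounded function by $O(\En)$. Hence \eqref{moments} gives
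\[
\int_Sf_{h_i}=O(\En),\qquad\int_S\theta f_{h_i}=O(\En),\qquad\int_S\theta\,(1+nf_a)=O(\En).
\]
Since $\int_S\theta=0$, the last relation says that $\int_S\theta f_a=O(\En)$. In the same way,
\[
\Per(\Sigma)=|\Gamma_0|+b=n\omega_n+(n-1)\int_Sf_a+O(\En).
\]
By \eqref{exp} and our assumption, $|\Per(\Sigma)-n\omega_n|=O(\En)$. Thus $\int_Sf_a=O(\En)$ as well.

We have shown that $\|f_\phi-g\|_{L^2}^2=O(\En^2)=o(\En)$ for every $\phi$. Since $\int_{\Gamma_0}\phi^2\leq(1+C\kappa)\int_Sf_\phi^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fug}]
Suppose first that $\Per(\Sigma)-n\omega_n\leq\En$. For small $\kappa$, Lemma \ref{lemma:gap} gives
\[
(n-1)\int_{\Gamma_0}\phi^2\leq\frac12\int_{\Gamma_0}|\nabla\phi|^2+o(\En)
\]
for every component $\phi$ of $F$. In particular $\int_{\Gamma_0}|F|^2\leq\int_{\Gamma_0}\tau^2+o(\En)$. Then \eqref{exp} yields
\[
\Per(\Sigma)-n\omega_n\geq\Big(\frac1{4n}-C\kappa\Big)\int_{\Gamma_0}\tau^2+c\kappa^2b-o(\En)\geq c_\kappa\En,
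\]
provided $\kappa$ is small and $j$ is large. If instead $\Per(\Sigma)-n\omega_n>\En$, the same conclusion is trivial. We now fix $\kappa$. Since $\Per(\Sigma)-n\omega_n=n\omega_n\delta(\Sigma)$, a second use of \eqref{exp} gives
\begin{equation}\label{energy}
\En+\int_{\Gamma_0}|\nu-e|^2\leq C\delta(\Sigma).
\end{equation}
In particular $\int_\Sigma|H|\leq C\delta(\Sigma)$. It remains to estimate the three terms in the asymmetry.

\medskip\noindent
\textit{Tilt.} The field $X=h$ has $\mdiv_\Sigma X=|\nabla^\Sigma h|^2=\frac12|T_x\Sigma-\Pi|^2$. On $\Gamma_0$ we have $|x^\top|\leq C\tau$, so the component of $\nu$ in $\Pi^\perp$ is at most $|\nu-e|+C(|h|+\tau)$. By \eqref{firstvar} and \eqref{energy},
\[
\frac12\int_\Sigma|T_x\Sigma-\Pi|^2\leq C\int_{\Gamma_0}|h|\big(|\nu-e|+|h|+\tau\big)+Cb\leq C\delta(\Sigma).
\]

\noindent
\textit{Height.} Taking $X=|h|^2x$ in \eqref{firstvar}, we get
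\[
n\int_\Sigma|h|^2\leq C\int_\Sigma|h|\,|\nabla^\Sigma h|+C\int|h|^2\,d\mu .
\]
By Young's inequality, the tilt estimate and \eqref{energy}, $\int_\Sigma|h|^2\leq C\delta(\Sigma)$.

\medskip\noindent
\textit{Projection.} Let $D'=\Pi\cap B_{3/4}$. The set $\pr(\Gamma_0)$ does not meet $D'$, and $|D'\setminus E|=o(1)$. So \eqref{odd} and the relative isoperimetric inequality in $D'$ give $|D'\setminus E|\leq Cb$.

The points of $\Gamma\setminus\Gamma_0$ with $|x'|\geq1/2$ cover a set of directions of measure at most $Cb$. By Lemma \ref{lemma:small}, every direction outside a set of measure $C\En$ therefore has the following property: the half-line $\{t\theta:t\geq1/2\}$ meets $\pr(\Gamma)$ only at the projection of one point $x\in\Gamma_0$. On such a half-line, $\chi_E$ is constant for $1/2<t<1+a(x)$. Integrating in polar coordinates, we obtain
\[
|D\setminus\pr(\Sigma)|\leq|D\setminus E|\leq C|D'\setminus E|+C\En+C\int_{\Gamma_0}|a|\leq C\sqrt{\En}.
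\]
By \eqref{energy}, we conclude that $\alpha(\Sigma)^2\leq C\delta(\Sigma)$.
\end{proof}

To deduce Theorem \ref{teo:local} we remove the parts of $\Sigma$ that lie far from the disc. This is done by a standard truncation argument (compare \cite{FuMP}).

\begin{proof}[Proof of Theorem \ref{teo:local}]
Suppose that the theorem fails. After similarities, we obtain submanifolds $\Sigma=\Sigma_j$ with $|\Sigma|=\omega_n$, $|\pr(\Sigma\cap B_1)|\to\omega_n$ and
\begin{equation}\label{contra}
\delta(\Sigma)<\frac1j\Big(\alpha(\Sigma)^2+\int_\Sigma|H|\Big).
\end{equation}
The asymmetry is bounded and $\int_\Sigma|H|\leq n\omega_n(1+\delta(\Sigma))$. Hence $\delta(\Sigma)\leq o(1)$.

Put
\[
v(t)=|\Sigma\setminus B_t|,\qquad\beta(t)=\Hau^{n-1}(\Sigma\cap\de B_t),\qquad\mu_t=\mu(\R^{n+m}\setminus B_t).
\]
Then $v(1)=o(1)$. For almost every $t$, the sphere $\de B_t$ is transversal to $\Sigma$ and to $\Gamma$, and $\beta(t)\leq-v'(t)$. Among these radii there is one with
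\[
1<t<1+\frac{4n}{c_0}v(1)^{1/n}+\frac1j,\qquad\beta(t)\leq\frac{c_0}4v(t)^{(n-1)/n}.
\]
Indeed, otherwise $v$ would be positive and $(v^{1/n})'<-c_0/(4n)$ almost everywhere on this interval, which is impossible.

By \eqref{MS} applied to $\Sigma\setminus B_t$, we have $\mu_t+\beta(t)\geq c_0v(t)^{(n-1)/n}$. Hence $\mu_t\geq3\beta(t)$ and $v(t)=o(\mu_t)$. If $v(t)=0$ we set $\Sigma'=\Sigma$. Otherwise $\mu_t>0$, and we round off the corners of $\Sigma\cap\overline B_t$, whose total boundary is $\Per(\Sigma)-\mu_t+\beta(t)$. In both cases we obtain a submanifold $\Sigma'\subset\Sigma\cap\overline B_t$ with
\[
\Per(\Sigma')\leq\Per(\Sigma)-\frac{\mu_t}2,\qquad|\Sigma\setminus\Sigma'|\leq2v(t),\qquad\int_{\Sigma\setminus\Sigma'}|H|\leq2\mu_t .
\]
Since $v(t)=o(\mu_t)$, it follows that $\delta(\Sigma')\leq\delta(\Sigma)-c\mu_t$ for large $j$.

We have $\Sigma'\subset B_{1+o(1)}$, and both $|\Sigma'|$ and $|\pr(\Sigma')|$ tend to $\omega_n$. The number of preimages under $\pr|_{\Sigma'}$ has integral at most $|\Sigma'|$, so it converges to $\chi_D$ in $L^1(\Pi)$. Thus $\Sigma'$ satisfies \eqref{hyp} after a dilation by a factor $1+o(1)$. By Proposition \ref{prop:fug},
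\[
\delta(\Sigma)\geq c\Big(\alpha(\Sigma')^2+\int_{\Sigma'}|H|+\mu_t\Big).
\]
Comparing concentric discs, we see that $\alpha(\Sigma)^2\leq C\alpha(\Sigma')^2+C|\Sigma\setminus\Sigma'|$. Hence $\Sigma$ satisfies \eqref{QII} with a constant independent of $j$. This contradicts \eqref{contra} for large $j$.
\end{proof}

\section{The sharp quantitative inequality and a consequence}

\begin{proof}[Proof of Theorem \ref{teo:quant}]
Let $\eps$ be given by Theorem \ref{teo:local}, and let $\delta_0$ be given by Theorem \ref{teo:red} for this $\eps$. If $\delta(\Sigma)<\delta_0$, then $\Sigma$ is $\eps$-nearly flat and \eqref{QII} holds. If $\delta(\Sigma)\geq\delta_0$, then
\[
\alpha(\Sigma)^2+r^{1-n}\int_\Sigma|H|\leq C(1+\delta(\Sigma))\leq C\Big(1+\frac1{\delta_0}\Big)\delta(\Sigma).
\]
There are only five values of $m$, so the constant can be chosen to depend on $n$ alone.
\end{proof}

Theorem \ref{teo:quant} identifies the equality cases. It also shows that the mean curvature term in the sharp inequality can be given a coefficient smaller than one.

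\begin{cor}
There is $\lambda=\lambda(n)<1$ such that, for $m\leq4$ and every $\Sigma\subset\R^{n+m}$,
\[
|\de\Sigma|+\lambda\int_\Sigma|H|\geq n\omega_n^{1/n}|\Sigma|^{(n-1)/n},
\]
with equality if and only if $\Sigma$ is a flat round disc.
\end{cor}

\begin{proof}
Multiply \eqref{QII} by $n\omega_nr^{n-1}$ and take $\lambda=1-cn\omega_n$. Equality forces $\alpha(\Sigma)=0$.
\end{proof}

\end{document}
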